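\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theor<zeekay></zeekay>em}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbf M}
\newcommand{\m}{\mathbf m}
\newcommand{\FL}{\mathbf L}
\newcommand{\FP}{\mathbf P}
\newcommand{\CE}{\mathcal E}
\newcommand{\CD}{\mathcal D}
\newcommand{\CG}{\mathcal G}
\newcommand{\CK}{\mathcal K}
\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\newcommand{\CR}{\mathcal R}
\newcommand{\CT}{\mathcal T}
\newcommand{\sE}{\mathsf E}
\newcommand{\sB}{\mathsf B}
\newcommand{\sU}{\mathsf U}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\eps}{\epsilon}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\La}{\Lambda}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!| #1|\!|\!|}
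\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Landau damping for the Vlasov-Maxwell-Boltzmann system]{Landau damping of the electromagnetic field for the weakly collisional Vlasov-Maxwell-Boltzmann system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the one-species hard-sphere Vlasov-Maxwell-Boltzmann system on the three-dimensional torus, with a uniform ionic background and a small collision frequency $\nu$. Sobolev perturbations of a Maxwellian of size $\eps_0\nu$ produce global solutions which approach an oscillating Maxwellian. Up to its spatial mean, the whole electromagnetic field is Landau damped at a rate independent of $\nu$, each power of time costing one derivative. The size restriction in this estimate is optimal up to a constant. We also show that no restriction independent of $\nu$ suffices, even for analytic data. In particular, the Mouhot-Villani theorem fails for the classical Vlasov-Maxwell system, although linear Landau damping holds. The cause is a chain of echoes between light waves.
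\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}

Electrons which move through a uniform background of ions, collide with each other and generate an electromagnetic field obey the Vlasov-Maxwell-Boltzmann system
\begin{equation}\label{VMB}
\left\{\begin{aligned}
&\pa_tF+v\cdot\na_xF+(E+v\times B)\cdot\na_vF=\nu Q(F,F),\\
&\pa_tE-\na_x\times B=-\int vF\,dv,\qquad \pa_tB+\na_x\times E=0,\\
&\na_x\cdot E=\int F\,dv-1,\qquad \na_x\cdot B=0.
\end{aligned}\right.
\end{equation}
Here $v\in\R^3$, and $x$ lies in $\mathbb T^3=(\R/2\pi\mathbb Z)^3$, which is given total measure one. The number $\nu\in[0,1]$ is the collision frequency, and
\[
Q(F,G)=\iint_{\R^3\times S^2}(F'G'_*-FG_*)\,|(v-v_*)\cdot\omega|\,d\omega\,dv_*
\]
is the hard-sphere operator, with $v'=v-[(v-v_*)\cdot\omega]\omega$ and $v_*'=v+v_*-v'$. We consider solutions near $\M=(2\pi)^{-3/2}e^{-|v|^2/2}$.

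For $\nu=1$ and $x\in\R^3$, Duan \cite{Duan} found that the field has a dissipation of regularity-loss type. That dissipation is drawn from $Q$, and the estimates degenerate as $\nu\to0$, which is the regime of hot plasmas. We ask three questions. {\it (i) Does the field decay at a rate independent of $\nu$? (ii) How small must the perturbation be in terms of $\nu$? (iii) Can its size be independent of $\nu$ for analytic data, as in the electrostatic case?}

Consider first the linearized system with a source $\CR$,
\begin{equation}\label{lin}
\left\{\begin{aligned}
&\pa_th+v\cdot\na_xh-E\cdot v\M^{1/2}=\nu\FL h+\CR,\\
&\pa_tE-\na_x\times B=-\int v\M^{1/2}h\,dv,\qquad \pa_tB+\na_x\times E=0,\\
&\na_x\cdot E=\int\M^{1/2}h\,dv,\qquad\na_x\cdot B=0.
\end{aligned}\right.
\end{equation}
The linearized collision operator $\FL$ and the projection $\FP$ onto its kernel are recalled in Section \ref{s2}.

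\begin{theorem}\label{t1}
There is an absolute constant $C$ such that, for $0\le\nu\le1$, every smooth solution of \eqref{lin} with zero spatial mean and rapid decay in $v$ satisfies
\begin{multline*}
\|[h,E,B](t)\|^2+\int_0^t\Big(\nu\|\br v^{1/2}h\|^2+\||\na_x|^{1/2}\FP h\|^2+\||\na_x|^{-1/2}[E,B]\|^2\Big)ds\\
\le C\Big(\|[h,E,B](0)\|+\int_0^t\|\CR\|\,ds\Big)^2.
\end{multline*}
\end{theorem}

We turn to \eqref{VMB}. Data $[F_0,E_0,B_0]$ are \emph{admissible} if $F_0\ge0$, the last line of \eqref{VMB} holds, and $\int B_0\,dx=0$. Their \emph{size} is
\[
\|\M^{-3/4}(F_0-\M)\|_{H^N_{x,v}}+\|[E_0,B_0]\|_{H^N}.
\]
Uniform plasma oscillations are not damped, so we separate them. Put
\[
u(t)=\iint vF\,dvdx,\qquad 3\theta(t)=\iint|v-u|^2F\,dvdx,\qquad \bar E(t)=\int E\,dx.
\]
Let $\M_t$ be the Maxwellian with density one, velocity $u(t)$ and temperature $\theta(t)$, and set
\[
g=\M^{-1/2}(F-\M_t),\qquad [\rho,J]=\int[1,v](F-\M_t)\,dv,\qquad U=[E-\bar E,B].
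\]
With $Y=t\na_x+\na_v$ and $\ga=(\alpha,\beta)$, write
\[
Z^\ga=\pa_x^\alpha Y^\beta,\qquad w(\ga)=|\alpha|+2|\beta|,\qquad n_\ga=(w(\ga)-N)_+.
\]
The energy functional and its dissipation rate are
\begin{align*}
\CE_N(t)&=\sum_{|\ga|\le N}(1+t)^{-2n_\ga}\|Z^\ga g\|^2+\sum_{j=0}^{N/2}(1+t)^{2j}\|U\|_{H^{N-j}}^2,\\
\CD_N(t)&=\|[\rho,J]\|_{H^{N+1/2}}^2+\|U\|_{H^{N-1/2}}^2.
\end{align*}
Neither of them involves $\nu$.

\begin{theorem}\label{t2}
Let $N\ge40$ be even. There are $\eps_0,C>0$, depending only on $N$, with the following property. If $0<\nu\le1$ and the data are admissible of size $\eps\le\eps_0\nu$, then \eqref{VMB} has a unique global solution, $F\ge0$, and
\begin{equation}\label{main}
\CE_N(t)+\int_0^t\CD_N(s)\,ds\le C\eps^2,\qquad t\ge0.
\end{equation}
In particular,
\[
\|[E-\bar E,B](t)\|_{H^{N-j}}\le C\eps(1+t)^{-j},\qquad 0\le j\le N/2.
\]
Moreover $\|g(t)\|\le C\eps(1+\nu t)^{-1}$, and there are $z_\infty\in\mathbb C^3$ and $\theta_\infty>0$ such that
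\[
|u+i\bar E-e^{-it}z_\infty|+|\theta-\theta_\infty|\le C\eps^2(1+t)^{1-N/2}.
\]
\end{theorem}

The next result shows that \eqref{main} is false whenever $\eps\to0$ and $\eps/\nu\to\infty$.

\begin{theorem}\label{t3}
Let $N\ge40$ be even and let $\La$ be large in terms of $N$. If $\eps>0$ and $\La^7\nu\le\eps\le\La^{-7}$, there are admissible data of size at most $\eps$ for which no solution satisfies
\begin{equation}\label{false}
\CE_N(t)+\int_0^t\CD_N(s)\,ds\le\La^2\eps^2\qquad\text{for all }0\le t\le\La^5/\eps.
\end{equation}
\end{theorem}

The last result answers question (iii) in the negative.

\begin{theorem}\label{t4}
Let $\lambda>0$. There are an integer $m$ and a constant $C$ such that, for every small $\eps>0$, one can find admissible data, a time $t_1\in[\eps^{-1/3},\eps^{-3}]$ and $\nu_0>0$ with the following properties.
\begin{itemize}
\item[(a)] $B_0=0$, and $F_0/\M-1$ and $E_0$ are trigonometric polynomials bounded by $C\eps$ on the strip $|\operatorname{Im}x|,|\operatorname{Im}v|\le\lambda$.
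\item[(b)] For each $0\le\nu\le\nu_0$ the solution is smooth on $[0,t_1]$, it has $\bar E\equiv0$, and
\[
\|[E,B](t_1)\|_{H^m}\ge t_1^{-m}.
\]
\end{itemize}
\end{theorem}

\begin{remark}
For the Vlasov-Poisson system the field decays exponentially, uniformly on an analytic neighborhood of $\M$ \cite{MV}. Theorem \ref{t4} with $\nu=0$ says that, for the Vlasov-Maxwell system, even the bound $\|U(t)\|_{H^m}\le C(1+t)^{-m-1}$ holds on no such neighborhood, whatever the radius of analyticity. By Theorem \ref{t2} this bound does hold for smooth data of size a small multiple of $\nu$.
\end{remark}

\begin{remark}
Both the damping and the instability of light waves come from particles whose velocity matches the phase speed of the wave. Such particles exist in the classical system \eqref{VMB}. We make no claim about its relativistic counterpart, where this resonance is absent.
\end{remark}

\subsection{Related work and key points in the proof}

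For $\nu=1$ and two species, global solutions near Maxwellians are due to Guo \cite{Guo} on the torus and to Strain \cite{St} in $\R^3$, and their decay to Duan and Strain \cite{DS}. The one-species system was treated in \cite{Duan}. The nonlinear decay left open there was obtained by Li, Yang and Zhong \cite{LYZ}, whose spectral analysis also gives the damping rate $|k|^{-1}$ of high-frequency light waves. Estimates uniform in the diffusive limit, where collisions are strong, can be found in \cite{LXZ}.

Nonlinear Landau damping for the Vlasov-Poisson system was proved by Mouhot and Villani \cite{MV}; see \cite{BMM} for Gevrey data and \cite{B21} for the obstruction caused by echoes in Sobolev spaces. Linear damping for the relativistic Vlasov-Maxwell system in $\R^3$ is studied in \cite{HNR}. The nonlinear results on Landau damping with weak collisions that we know of are electrostatic. The closest to Theorem \ref{t2} is that of Chaturvedi, Luk and Nguyen \cite{CLN}, and the sharpness of their threshold is the subject of \cite{ZZ}. Table 1 gives a comparison.

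\begin{table}[h]
\centering\small
\begin{tabular}{l|l|l}
\hline
&Sobolev data&Analytic data\\ \hline
Vlasov-Poisson-Fokker-Planck&$\nu^{1/3}$ \cite{B17}&independent of $\nu$ \cite{BZZ1}\\
Vlasov-Poisson-Landau&$\nu^{1/3}$ \cite{CLN}&independent of $\nu$ \cite{BZZ2}\\
Vlasov-Maxwell-Boltzmann&$\nu$ (Theorems \ref{t2}, \ref{t3})&tends to $0$ with $\nu$ (Theorem \ref{t4})\\ \hline
\end{tabular}
\medskip
\caption{Size of perturbations giving Landau damping uniformly in $\nu$}
\end{table}

The electrostatic proofs treat the force term as a source in a Volterra equation. This loses a derivative, which the Poisson equation gives back. The Maxwell equations give nothing back, and three points in our proof deal with this.

First, phase mixing is measured by a dissipation rate $\CG$, produced by bounded time-frequency multipliers whose commutators with the force term lose no derivative. Second, a multiplier which nearly vanishes at bounded velocity frequencies shows that the flux towards those frequencies is small. The Volterra equation is then needed only at bounded velocity frequencies. Third, since a light wave of frequency $k$ lives for a time $|k|$, the vector field $Y$ is counted as two spatial derivatives.

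For Theorem \ref{t4} we perturb an exact solution which has filaments in $v$ but no field. The echo of a light wave of frequency $k$ on these filaments is resonant with the light wave of frequency $k-1$. A chain of length proportional to $k\sim\eps^{-1/2}$ then overcomes any analytic weight.

Several tools are borrowed. The use of $Y$ together with a collision operator follows \cite{CLN}. Decreasing Gaussian weights appear for instance in \cite{AMUXY,BZZ1}. Our multipliers are ghost weights in the sense of \cite{Al,BGM}, summed over critical times as in \cite{WZ}. The passage from linear to nonlinear growth adapts the high-order expansion of Grenier \cite{Gr}.

\subsection{Notations}

The constants $C,c>0$ never depend on $\nu$, $\eps$ or time. We write $\|\cdot\|$ and $\br{\cdot,\cdot}$ for the $L^2$ norm and inner product, $\br v=(1+|v|^2)^{1/2}$, and $\Phi=E+v\times B$. The Fourier transform is $\hat h(k,\eta)=\iint e^{-ik\cdot x-i\eta\cdot v}h\,dvdx$, and $V_k$ is the $k$-th Fourier coefficient of $V(x)$. Free transport becomes $D=\pa_t-k\cdot\na_\eta$, and $Y$ has symbol $i(\eta+kt)$. A symbol and its multiplier are denoted by the same letter.

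Section \ref{s2} collects preliminaries. Theorem \ref{t1} is proved in Section \ref{s3}, Theorem \ref{t2} in Section \ref{s4}, and Theorems \ref{t3} and \ref{t4} in Section \ref{s5}.

\section{Moment equations and preliminaries}\label{s2}

The functions $\rho$, $J$ and $B$ have zero mean. Integrating \eqref{VMB} gives
\begin{equation}\label{mom}
\bar E'=-u,\quad u'-\bar E=\int\big(\rho(E-\bar E)+J\times B\big)dx,\quad
\tfrac32\theta'=\int(E-\bar E)\cdot J\,dx-u\cdot(u'-\bar E).
\end{equation}

For functions of $v$ define
\[
\CT(f_1,f_2,\varphi)=\iint\varphi_*\,(f_1'f_{2*}'-f_1f_{2*})\,|(v-v_*)\cdot\omega|\,d\omega\,dv_*.
\]
If $\m$ is a centered isotropic Gaussian, then $Q(\m f_1,\m f_2)=\m\CT(f_1,f_2,\m)$. The Cauchy-Schwarz inequality in $(v,v_*,\omega)$ and the change of variables $(v,v_*)\to(v',v_*')$ give
\begin{equation}\label{tri}
|\br{\CT(f_1,f_2,\varphi),\psi}|\le C\|\br v\varphi\|\big(\|f_1\|\|\br v^{1/2}f_2\|+\|\br v^{1/2}f_1\|\|f_2\|\big)\|\br v^{1/2}\psi\|,
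\end{equation}
and also
\begin{equation}\label{tri2}
\|\br v^{-1}\CT(f_1,f_2,\varphi)\|\le C\|\br v\varphi\|\|f_1\|\|f_2\|.
\end{equation}
By translation invariance, $\na_v$ and hence $Y$ obey the Leibniz rule in the three arguments of $\CT$. By conservation of momentum there is a similar rule for $v$:
\[
v\CT(f_1,f_2,\varphi)=\CT(vf_1,f_2,\varphi)+\CT(f_1,vf_2,\varphi)-\CT(f_1,f_2,v\varphi).
\]
The operator $\FL h=\CT(\M^{1/2},h,\M^{1/2})+\CT(h,\M^{1/2},\M^{1/2})$ has kernel spanned by $[1,v,|v|^2]\M^{1/2}$. If $\FP$ is the orthogonal projection onto this kernel, then \cite{CIP}
\begin{equation}\label{coer}
-\br{\FL h,h}\ge c\|\br v^{1/2}(1-\FP)h\|^2.
\end{equation}

\begin{lemma}\label{loc}
Let $n\ge4$, let $p(t)>0$ be smooth with $p'<0$, and put $G=e^{p|v|^2}F$. Admissible data with $[G,E,B](0)\in H^n$ give a unique local solution with $[G,E,B]\in C_tH^n$, $|v|G\in L^2_tH^n$ and $F\ge0$. It continues as long as its $H^n$ norm is bounded, retains any higher regularity of the data, and depends continuously in $H^{n-1}$ on the data and on $\nu\in[0,1]$.
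\end{lemma}

\begin{proof}
This is the usual iteration, with the gain term explicit and the loss term implicit \cite{Guo}. We only point out why no smallness is needed. One has
\[
\pa_tG+v\cdot\na_xG+\Phi\cdot\na_vG+|p'||v|^2G=2p\,v\cdot E\,G+\nu\CT(G,G,e^{-p|v|^2}).
\]
By \eqref{tri}, $y=\|[G,E,B]\|_{H^n}$ satisfies
\[
yy'+|p'|\,\|vG\|_{H^n}^2\le C(1+y)y\,\|\br vG\|_{H^n},
\]
so $y'\le C(1+y)^3$ locally in time. Differences and higher derivatives satisfy linear estimates of the same form.
\end{proof}

For $k\ne0$ and $\re z\ge0$ put $\Sigma=\int_0^\infty e^{-zt-|k|^2t^2/2}dt$ and
\[
D_\parallel(z,k)=1+|k|^{-2}(1-z\Sigma),\qquad D_\perp(z,k)=z^2+|k|^2+z\Sigma.
\]

\begin{lemma}\label{disp}
One has $|D_\parallel|\ge c$, $|D_\perp|\ge c(1+|z^2+|k|^2|)$ and $|D_\perp|\ge(\re z)\max(|z|,|k|)$.
\end{lemma}

\begin{proof}
For $\re z>0$, $\Sigma=\int(z+i|k|v_1)^{-1}\M\,dv$. Thus $|k|\re\Sigma$ is a Poisson integral of a Gaussian. It is a continuous, strictly positive function of $z/|k|$ on the closed half-plane. Also $|k||\Sigma|\le\sqrt{\pi/2}$, and $|z\Sigma|\le2$ by an integration by parts. The identity
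\[
\re(D_\perp/z)=(1+|k|^2/|z|^2)\re z+\re\Sigma
\]
gives the third bound, and gives $|D_\perp|\ge c$ for $|k|/2\le|z|\le2|k|$. For smaller $|z|$ we have $|D_\perp|\ge\frac34-\frac12\sqrt{\pi/2}>0$, and for larger $|z|$ we have $|D_\perp|\ge1$. Together with $|z\Sigma|\le2$ this proves the second bound.

Finally, $zD_\parallel=z+\int v_1^2(z+i|k|v_1)^{-1}\M\,dv$ has positive real part for $z\neq0$, and $D_\parallel(0,k)>1$. Since $D_\parallel\to1$ as $|z|+|k|\to\infty$, the first bound follows.
\end{proof}

\section{Linear non-homogeneous system}\label{s3}

We prove Theorem \ref{t1} in a form which allows a given Lorentz force $\Phi$ and the damping
\[
q=\de(1+t)^{-2}|v|^2+n(1+t)^{-1},\qquad 0\le\de\le1,\quad 0\le n\le N.
\]
On $[0,T]$, let $h$ and a field $\sU=[\sE,\sB]$ of zero mean solve
\begin{equation}\label{h}
\pa_th+v\cdot\na_xh+\Phi\cdot\na_vh+qh-\sE\cdot v\M^{1/2}=\nu\FL h+\CR
\end{equation}
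and, on the modes $k\ne0$,
\begin{equation}\label{max}
\begin{aligned}
&\pa_t\sE-\na_x\times\sB=-\int v\M^{1/2}h\,dv+r_1,\qquad\pa_t\sB+\na_x\times\sE=r_2,\\
&\na_x\cdot\sE=\int\M^{1/2}h\,dv+r_3,\qquad\na_x\cdot\sB=0.
\end{aligned}
\end{equation}
The dissipation rate due to phase mixing is
\[
\CG(\psi)=\sum_{j\in\mathbb Z^3}\sum_{\ell\ne0}\int\frac{|\ell|\,|\hat\psi(j+\ell,\eta)|^2}{\br j^5\br{\eta+jt}^3}\,d\eta.
\]
If $V(x)$ has zero mean, the Cauchy-Schwarz inequality in $(j,\ell,\eta)$ gives
\begin{equation}\label{react}
|\br{VG,\psi}|\le C\|V\|_{\dot H^{-1/2}}\,\CG(\psi)^{1/2}\sum_{|\ga|\le4}\|Z^\ga G\|.
\end{equation}
In particular $\|\int\psi\varphi\,dv\|_{\dot H^{1/2}}^2\le C_\varphi\CG(\psi)$ for Schwartz functions $\varphi(v)$. Define
\begin{align*}
\tn\psi^2&=\sup_{[0,T]}\|\psi\|^2+\int_0^T\big(\nu\|\br v^{1/2}\psi\|^2+\|q^{1/2}\psi\|^2+\CG(\psi)\big)dt,\\
\tn\sU^2&=\sup_{[0,T]}\|\sU\|^2+\|\sU\|^2_{L^2_t\dot H^{-1/2}},\qquad
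\|\CR\|_*=\sup_{\tn\psi\le1}\int_0^T|\br{\CR,\psi}|\,dt,
\end{align*}
and, with $\bar h=\int h\,dx$,
\[
I=\|[h,\sU](0)\|+\|\CR\|_*+\|[r_1,r_2]\|_{L^1_tL^2+L^2_t\dot H^{1/2}}+\|r_3\|_{L^2_t\dot H^{1/2}}+\nu^{1/2}\|\FP\bar h\|_{L^2_{t,v}}.
\]

\begin{lemma}\label{key}
There are $\kappa,C>0$, depending only on $N$, such that the following holds. If the fields in $\Phi$ satisfy
\begin{equation}\label{small}
|\bar E|\le\kappa\nu,\qquad\|[E-\bar E,B]\|_{H^3}\le\kappa\de(1+t)^{-4},
\end{equation}
then smooth solutions of \eqref{h}, \eqref{max} with finite norms satisfy $\tn h+\tn\sU\le CI$. The same holds for \eqref{h} alone, with $\sU=0$ and $r_1=r_2=r_3=0$.
\end{lemma}

Theorem \ref{t1} is the case $\Phi=0$, $q=0$, $r_i=0$, $\bar h=0$. In the proof we write
\[
S=\tn h+\tn\sU,\qquad X=\big((I+\kappa S)S\big)^{1/2}.
\]
We may assume $I\le S$ and $\kappa\le1$, so that $I+\kappa S\le CX\le CS$. It suffices to prove $S\le CX$ with $C$ independent of $\kappa$, and then to take $\kappa$ small.

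\subsection{Time-frequency functionals and phase mixing}

The operator $\Phi\cdot\na_v$ is skew, and the coupling terms cancel in the energy identity. Hence \eqref{coer} gives
\begin{equation}\label{en}
\sup_{[0,T]}\|[h,\sU]\|^2+\int_0^T\big(\nu\|\br v^{1/2}(1-\FP)h\|^2+\|q^{1/2}h\|^2\big)dt\le CX^2.
\end{equation}
By \eqref{tri} and \eqref{en}, the function $\CN=\nu\FL h-qh+\CR$ satisfies $\|\CN\|_*\le CX$.

For a real symbol $\mu(t,k,\eta)$ let $[\mu]$ be the supremum of
\[
|\mu|+|\na_\eta\mu|+\frac{|\eta|}{(1+t)^2}\Big(|\na_\eta\mu|+\max_{|k'-k|=1}|\mu(t,k',\eta)-\mu(t,k,\eta)|\Big).
\]
The multiplier $\mu$ is bounded on $L^2$ with the weights $1$ and $\br v$, hence also with $\br v^{1/2}$. Therefore $\tn{\mu h}\le C[\mu]S$.

It commutes with $\bar E\cdot\na_v$. For $\ell\ne0$ put $\Phi_\ell=E_\ell+v\times B_\ell$ and $\mu^\ell=\mu(t,k+\ell,\eta)$. The commutator of $\mu$ with $e^{i\ell\cdot x}\Phi_\ell\cdot\na_v$ is
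\[
e^{i\ell\cdot x}\big\{\Phi_\ell\cdot\na_v(\mu^\ell-\mu)+\big((\mu^\ell v-v\mu^\ell)\times B_\ell\big)\cdot\na_v\big\}.
\]
Summing in $\ell$ and using \eqref{small}, we get
\[
|\re\br{\Phi\cdot\na_vh,\mu h}|\le C[\mu]\kappa\de(1+t)^{-2}\|h\|\|\br vh\|,
\]
whose time integral is at most $C[\mu]\kappa S^2$. Differentiating $\br{\mu h,h}$ in time therefore yields
\begin{equation}\label{mult}
-\int_0^T\br{(D\mu)h,h}\,dt\le C[\mu]XS+2\int_0^T|\br{\sE\cdot v\M^{1/2},\mu h}|\,dt.
\end{equation}

Fix a smooth nonincreasing $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $j\in\mathbb Z^3$ and $R\ge1$ set $\ell=k-j$, $y=\eta+jt$ and
\[
\mu_{j,R}=1-\chi\Big(\frac{|y+\ell t|}{4R|\ell|(1+t)}\Big)\Big(1-\frac{\ell\cdot y}{|\ell|\sqrt{R^2+|y|^2}}\Big),
\]
with $\mu_{j,R}=1$ if $\ell=0$. The cutoff equals $1$ for $|y|\le2R|\ell|(1+t)$ and vanishes for $|y|\ge9R|\ell|(1+t)$. Thus $|\na_\eta\mu_{j,R}|\le C/\br y$. A unit difference in $k$ is at most $C/\br\ell$, and it vanishes unless $|y|\le CR\br\ell(1+t)$. Since $|\eta|\le|y|+|j|t$, we obtain $[\mu_{j,R}]\le CR\br j$.

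Next, $Dy=-\ell$ and $D(y+\ell t)=0$, so the cutoff increases along $D$. It multiplies a nonnegative factor. Hence
\begin{equation}\label{Dmu}
-D\mu_{j,R}\ge\frac{|\ell|R^2}{(R^2+|y|^2)^{3/2}}-\frac1{(1+t)^3},
\end{equation}
where the last term accounts for the region in which the cutoff is not $1$.

Use $\mu=\sum_j\br j^{-5}\mu_{j,1}$ in \eqref{mult}. By \eqref{react}, \eqref{en} and \eqref{Dmu},
\[
\int_0^T\CG(h)\,dt\le CXS+C\|\sU\|^2_{L^2_t\dot H^{-1/2}}.
\]
Since $\|\br v^{1/2}\FP h\|^2\le C\CG(h)+C\|\FP\bar h\|^2$, this and \eqref{en} give
\begin{equation}\label{S}
S^2\le CXS+C\|\sU\|^2_{L^2_t\dot H^{-1/2}}.
\end{equation}
This settles the case $\sU=0$.

Now use $\mu=\mu_{0,R}$. For $k\ne0$ we have $|\mu_{0,R}|\le|\eta|/R$, so the last term in \eqref{mult} is at most $CS^2/R$. Therefore
\begin{equation}\label{flux}
\int_0^T\sum_k\frac{|k|}R\int_{|\eta|\le2R}|\hat h|^2\,d\eta\,dt\le\Xi^2,\qquad\Xi^2:=C_RXS+\frac CRS^2.
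\end{equation}
Below, the constants in $\Xi$ may change, but $C$ stays independent of $R$.

\subsection{Dissipation of the electromagnetic field}

Let $\phi$ solve $\pa_t\phi+v\cdot\na_x\phi=\sE\cdot v\M^{1/2}$ with $\phi(0)=0$. We claim that
\begin{equation}\label{resp}
\Big\|\int(h-\phi)\varphi\,dv\Big\|_{L^2_t\dot H^{1/2}}\le\Xi\qquad\text{for }\varphi=\M^{1/2},\ v_i\M^{1/2}.
\end{equation}
Take $b(t,x)$ of zero mean with $\|b\|_{L^2_t\dot H^{-1/2}}=1$, and solve $\pa_t\psi+v\cdot\na_x\psi=-b\varphi$ with $\psi(T)=0$. Then
\[
\hat\psi(t,k,\eta)=\int_t^Tb_k(s)\hat\varphi(\eta-k(s-t))\,ds.
\]
The Cauchy-Schwarz inequality gives $\sup_t\|\psi\|\le C$. Let $d_\pm$ be the distance from the origin to the half-line $\eta\pm k[0,\infty)$. Young's inequality in $t$ gives
\[
\|[\hat\psi,\na_\eta\hat\psi](\cdot,k,\eta)\|_{L^2_t}\le\frac{C\|b_k\|_{L^2_t}}{|k|\br{d_-}^4},\qquad
\|\hat\phi(\cdot,k,\eta)\|_{L^2_t}\le\frac{C\|\sE_k\|_{L^2_t}}{|k|\br{d_+}^4}.
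\]
Both distances are at least the distance from $\eta$ to the line $\R k$, and the larger one equals $|\eta|$. With $\chi_R=\chi(|\eta|/R)$, it follows that
\begin{equation}\label{psi}
\int_0^T\sum_k\frac{|k|}R\int_{|\eta|\le2R}|\hat\psi|^2\,d\eta\,dt\le C,\qquad\tn{\chi_R\psi}+\tn{\na_v\chi_R\psi}\le C_R.
\end{equation}
Testing the equation of $h-\phi$ against $\chi_R\psi$ gives
\begin{multline*}
\int_0^T\br{h-\phi,b\varphi}\,dt=\br{h(0),\chi_R\psi(0)}+\int_0^T\big(\br{\CN,\chi_R\psi}+\br{h,\Phi\cdot\na_v\chi_R\psi}\big)dt\\
+\int_0^T\br{h-\phi,(D\chi_R)\psi+(1-\chi_R)(b\varphi)}\,dt.
\end{multline*}
By \eqref{small} and \eqref{psi}, the terms on the right of the first line are at most $C_RX$. Since $|D\chi_R|\le C|k|/R$, the pairing of $h$ with $(D\chi_R)\psi$ is at most $\Xi$, by \eqref{flux} and \eqref{psi}. The pairing of $\phi$ with $(D\chi_R)\psi$ is at most $CS/R$, because $\br{d_+}^{-4}\br{d_-}^{-4}\le\br\eta^{-4}$. The term with $1-\chi_R$ is at most $CS/R$ by the decay of $\hat\varphi$. This proves \eqref{resp}.

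The moments of $\phi$ are explicit. Insert \eqref{resp} in \eqref{max}, and write $\perp$ for the component orthogonal to $k$. We find
\begin{gather*}
k\cdot\sE_k+\int_0^t(t-s)e^{-|k|^2(t-s)^2/2}\,k\cdot\sE_k(s)\,ds=s_{0,k},\\
\pa_t\sE_k^\perp-ik\times\sB_k+\int_0^te^{-|k|^2(t-s)^2/2}\,\sE_k^\perp(s)\,ds=s_{1,k},\qquad
\pa_t\sB_k+ik\times\sE_k^\perp=s_{2,k},
\end{gather*}
where $\|s_0\|_{L^2_t\dot H^{1/2}}+\|[s_1,s_2]\|_{L^1_tL^2+L^2_t\dot H^{1/2}}\le\Xi$.

Extend the sources by zero for $t>T$ and take Laplace transforms. The first equation has symbol $D_\parallel$. The inverse symbol of the other two is bounded by $C(|z|+|k|)/|D_\perp|$. By Lemma \ref{disp}, on vertical lines in $\re z>0$ this function has $L^\infty$ norm at most $C|k|$ and $L^2$ norm at most $C|k|^{1/2}$. We use the first bound for the $L^2_t$ sources, and the second for the $L^1_t$ sources and the initial data. Plancherel's theorem gives $\|\sU\|_{L^2_t\dot H^{-1/2}}\le\Xi$.

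Now \eqref{S} reads $S^2\le C_RXS+CS^2/R$. Fixing $R$ large gives $S\le CX$. This proves Lemma \ref{key} and Theorem \ref{t1}. \qed

\section{Nonlinear system}\label{s4}

Let $0<\de<1/10$, to be fixed later, and put
\[
p=\tfrac14+\tfrac\de{1+t},\qquad\m=(2\pi)^{-3/4}e^{-p|v|^2},\qquad F=\M_t+\m f,\qquad\tilde\m=\M_t/\m.
\]
The kinetic equation becomes
\begin{equation}\label{f}
\begin{aligned}
&\pa_tf+v\cdot\na_xf+\Phi\cdot\na_vf+\frac{\de|v|^2}{(1+t)^2}f
=(E-\bar E+u\times B)\cdot\frac{v-u}\theta\,\tilde\m+2p\,v\cdot E\,f\\
&\quad-\m^{-1}\big((u'-\bar E)\cdot\pa_u+\theta'\pa_\theta\big)\M_t
+\nu\big(\CT(\tilde\m,f,\m)+\CT(f,\tilde\m,\m)+\CT(f,f,\m)\big).
\end{aligned}
\end{equation}
We use two families of unknowns. The \emph{main} ones are
\[
h_\ga=c_\ga Z^\ga f,\qquad\sU_\ga=c_\ga Z^\ga U,\qquad c_\ga=\de^{|\beta|}(1+t)^{-n_\ga},\qquad|\ga|\le N.
\]
The \emph{auxiliary} ones are
\[
h_{\ga,i}=\de^{1+|\beta|}(1+\de\nu t)\,\mathsf v_iZ^\ga f,\qquad|\ga|\le16,\qquad\mathsf v_0=1,\quad\mathsf v_i=\de v_i\ \ (i=1,2,3).
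\]
Let $h$ and $\sU$ denote the vectors of all these unknowns. Within each family,
\begin{equation}\label{drop}
\text{removing a factor $Y$ or $v_i$ multiplies the coefficient by at least $\de^{-1}$.}
\end{equation}
In this section $C$ is independent of $\de$, while $C_\de$ may depend on it.

\begin{lemma}\label{apriori}
There are $\de,\eps_1>0$, depending only on $N$, such that the following holds. If a smooth solution satisfies
\begin{equation}\label{boot}
\|[h,\sU]\|+|u|+|\bar E|+|\theta-1|\le\eps_1\nu\qquad\text{on }[0,T],
\end{equation}
then $S:=\tn h+\tn\sU\le C\|[h,\sU](0)\|$. Here $q$ is taken with $n=n_\ga$ for $h_\ga$ and with $n=0$ for $h_{\ga,i}$.
\end{lemma}

\begin{proof}
We choose $\eps_1$ after $\de$, so that each quantity $C_\de\eps_1$ below is at most $\kappa\de$.

\emph{Step 1: the weights.} For $k\ne0$ let $a_\ga=c_\ga(ik)^\alpha(ikt)^\beta$, so that $(\sU_\ga)_k=a_\ga U_k$, and let $\Omega^2=|k|^2+\de|k|t$. With $j=|\beta|-n_\ga\ge0$, the symbol $a_\ga$ is a monomial in $k$ of degree $|\ga|$ times $\de^{|\beta|}t^j(t/(1+t))^{n_\ga}$. Moreover $|\ga|+j\le N$. Hence
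\begin{equation}\label{a}
c\,\Omega^N\le\sum_\ga|a_\ga|\le C\Omega^N,\qquad|\pa_ta_\ga|\le C\de\big(|k|^{-1}+(1+t)^{-2}\big)\Omega^N.
\end{equation}
Put $\vartheta(w)=\max(w-N,(w-N)/2)$. Since $\Omega^2\ge\de(1+t)$, for $|\ga|\le N$ we have
\begin{equation}\label{bds}
\|Z^\ga U\|\le C_\de(1+t)^{\vartheta(w(\ga))}\|\sU\|,\qquad\|Z^\ga f\|\le C_\de(1+t)^{n_\ga}\|h\|.
\end{equation}
The second bound also holds with the weight $\br v^{1/2}$ on both sides. The first bound and \eqref{boot} imply \eqref{small}. From the auxiliary unknowns,
\begin{equation}\label{low}
(1+t)\sum_{|\ga|\le16}\|\br vZ^\ga f\|\le C_\de\frac{1+t}{1+\nu t}\|h\|\le C_\de\eps_1.
\end{equation}

Each pair $[h_\ga,\sU_\ga]$ solves \eqref{h}, \eqref{max}, and each $h_{\ga,i}$ solves \eqref{h} with $\sE=0$, for suitable $\CR$ and $r_i$. We show that every term of $I$ other than the initial data is at most $C\de S$. Lemma \ref{key} then gives $S\le C\|[h,\sU](0)\|+C\de S$, and the lemma follows on fixing $\de$ small.

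\emph{Step 2: the Maxwell equations and the mean.} The functions $\m-\M^{1/2}$ and $\tilde\m-\M^{1/2}$ are $O(\de)$ in every Schwartz seminorm. Also
\[
t\na_x\int f\varphi\,dv=\int(Yf)\varphi\,dv+\int f\,\na_v\varphi\,dv.
\]
By \eqref{drop} and \eqref{react}, $c_\ga Z^\ga[\rho,J]$ therefore differs from $\int[1,v]\M^{1/2}h_\ga\,dv$ by at most $C\de S$ in $L^2_t\dot H^{1/2}$. The remaining part of $[r_1,r_2]$ is $(\pa_ta_\ga)U_k$. By \eqref{a}, it is at most $C\de S$ in $L^1_tL^2+L^2_t\dot H^{1/2}$.

The definition of $\M_t$ gives $\iint[1,v,|v|^2]\m f\,dvdx=0$, so $\|\FP\bar f\|\le C\de\|f\|$. On spatial means $Y$ acts as $\na_v$. Integrating by parts and using \eqref{drop}, we get $\|\FP\bar h\|\le C\de\|h\|$.

\emph{Step 3: terms of $\CR$ which do not involve products of $U$ and $f$.} Let $\tn\psi\le1$. The commutators of $Y$ with $q$, the derivative of $1+\de\nu t$, and the terms containing $\bar Ef$ contribute to $|\br{\CR,\psi}|$ at most
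\[
C\de^2(1+t)^{-2}\|\br vh\|\|\psi\|+C\de\nu\|\br v^{1/2}h\|\|\br v^{1/2}\psi\|.
\]
The first term on the right of \eqref{f} produces $\sE_\ga\cdot v\M^{1/2}$ in the equation of $h_\ga$. All its other contributions, in both families, have the form $\de V(x)\varphi(v)$, with $|V_k|\le C|\sU_k|$ and $\varphi$ bounded in the Schwartz class. They are handled by \eqref{react}. By \eqref{mom}, the term with $\M_t$ has norm at most $C(1+t)\|U\|\|f\|\le C_\de\eps_1(1+t)^{-2}\|h\|$.

The Leibniz rules for $\CT$, \eqref{tri} and \eqref{drop} show that the linear collision terms equal $\nu\FL h$, up to an error $C\de\nu\|\br v^{1/2}h\|\|\br v^{1/2}\psi\|$.

In the main family, the quadratic collision terms involve $Z^{\ga_1}f$ and $Z^{\ga_2}f$ with $\ga_1+\ga_2\le\ga$. Write $w_j=w(\ga_j)$ and suppose $w_1\le w_2$. Then $|\ga_1|\le2N/3$, $w_1\le N$ and
\[
(w_1+2-N)_++(w_2-N)_+\le(w_1+w_2-N)_+\le n_\ga.
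\]
We put $Z^{\ga_1}f$ in $L^\infty_x$, at the cost of two $x$-derivatives. Then \eqref{tri} and \eqref{bds} give the bound $C_\de\eps_1\nu\|\br v^{1/2}h\|\|\br v^{1/2}\psi\|$. The same bound holds in the auxiliary family. There one factor carries $1+\de\nu t$ and the weight $\mathsf v_i$, if present, and the other is put in $L^\infty_x$.

\emph{Step 4: products of $U$ and $f$.} In the main family the remaining terms have the form
\[
c_\ga\,P(v)\,Z^{\ga_1}U\,\na_v^jZ^{\ga_2}f,\qquad\ga_1+\ga_2\le\ga,\quad j\in\{0,1\},\quad|\ga_2|+j\le|\ga|,
\]
where $P$ is a polynomial of degree at most one.

If $w_2\le11$, apply \eqref{react} with $V=c_\ga Z^{\ga_1}U$ and $G=P\na_v^jZ^{\ga_2}f$. Since $\na_v=Y-t\na_x$, \eqref{low} bounds the pairing with $\psi$ by $C_\de\eps_1\|\sU\|_{\dot H^{-1/2}}\CG(\psi)^{1/2}$.

If $w_2\ge12$, then $|\ga_1|\le N-6$ and we put $Z^{\ga_1}U$ in $L^\infty$. Let $w_2'=\min(w_2,N)$. The function $\vartheta$ has slopes $\frac12$ and $1$, and $\vartheta(w)\le(w-N)_+$. Hence
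\[
n_\ga-(w_2-N)_+\ge(w_1+w_2'-N)_+\ge\vartheta(w_1)+6.
\]
By \eqref{bds}, the total power of $1+t$ is at most
\[
\vartheta(w_1+2)+1+(w_2+1-N)_+-n_\ga\le-2.
\]
So the pairing with $\psi$ is at most $C_\de\eps_1(1+t)^{-2}\|h\|\|\br v\psi\|$. This last bound also covers all such terms in the auxiliary family. Indeed, there $\|Z^{\ga_1}U\|_{L^\infty}\le C_\de\eps_1(1+t)^{-3}$ because $N\ge40$, and $\na_v$ costs one power of $1+t$.

Each bound in Steps 3 and 4 has time integral at most $C\de S$. This completes the proof.
\end{proof}

\noindent{\bf Proof of Theorem \ref{t2}:}
By Lemma \ref{loc} and approximation we may take smooth data. At $t=0$ the left side of \eqref{boot} is at most $C\eps$. As long as \eqref{boot} holds, Lemma \ref{apriori} gives $S\le C\eps$. By \eqref{mom} and \eqref{bds}, $z=u+i\bar E$ and $\theta$ then satisfy
\begin{equation}\label{ode}
|z'+iz|+|\theta'|\le C\eps^2(1+t)^{-N/2}.
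\end{equation}
Thus the left side of \eqref{boot} is at most $C\eps_0\nu$, which improves \eqref{boot} if $\eps_0$ is small.

On bounded time intervals $\|h\|$ controls $\|f\|_{H^N_{x,v}}$, so the solution is global by Lemma \ref{loc}. Since $g=e^{-\de|v|^2/(1+t)}f$, the estimate \eqref{main} follows from $S\le C\eps$, \eqref{a} and \eqref{react}. The decay of $g$ follows from the bound on $h_{0,0}$, and the last assertion from \eqref{ode}. \qed

\section{Perturbations above the threshold}\label{s5}

Throughout this section solutions depend only on $x=x_1$, $F$ is even in $v_3$, $E=(E_1,E_2,0)$, and the magnetic field is $(0,0,B)$. We also require $F$ to be invariant under $(x,v_1,v_2)\to-(x,v_1,v_2)$, with $E$ odd and $B$ even. These symmetries persist by uniqueness. They give $u=\bar E=0$ and $\Phi=(E_1+v_2B,\,E_2-v_1B,\,0)$.

\subsection{Optimality of the size restriction}\ 

\noindent{\bf Proof of Theorem \ref{t3}:}
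Put $T=\La^5/\eps$, $k=\lceil\La^6T\rceil$, $a=c_0\eps k^{-N}$ and $\psi(v_3)=\cos v_3-e^{-1/2}$. Note that $\int\psi\M\,dv_3=0$. For small $c_0=c_0(N)$, the data
\[
F_0=\M(1+c_0\eps\psi\cos x),\qquad E_0=0,\qquad B_0=a\cos kx
\]
are admissible of size at most $\eps$. Assume \eqref{false}. Then $|\theta-1|\le C\La^2\eps^2$ by \eqref{mom}.

The moments $[f_n,Q_n]=\iint v_2^n\psi\,[F,Q(F,F)]\,dv_2dv_3$ satisfy
\begin{equation}\label{fn}
\pa_tf_n+v_1\pa_xf_n=-\pa_{v_1}(E_1f_n+Bf_{n+1})+n(E_2-v_1B)f_{n-1}+\nu Q_n.
\end{equation}
For $n\le3$ and $|\ga|\le N$, \eqref{false} and \eqref{tri2} give
\begin{equation}\label{fnb}
\|Z^\ga[f_n,v_1f_n]\|\le C\La\eps(1+t)^{n_\ga},\qquad\|[Q_n,YQ_n,\pa_x^NQ_n]\|\le C\La\eps.
\end{equation}
Write $f_{n,j}(t,\zeta)=\hat f_n(t,j,\zeta-jt)$. Integrating \eqref{fn} with $n=2$ and using the decay of $U$ in \eqref{false}, we get, for some $c_1>0$,
\begin{equation}\label{prof}
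\|\br\zeta(f_{2,-1}(t)-c_1\eps e^{-\zeta^2/2})\|\le C(\La^2\eps^2+\nu T\La\eps)\le C\eps/\La.
\end{equation}
Let $U^0$ be the vacuum field with the same data, so that $E_1^0=0$ and $B^0=a\cos kt\cos kx$. The bound on $J$ in \eqref{false} gives
\begin{equation}\label{vac}
|U_\ell-U^0_\ell|\le CT^{1/2}k^{-N-1/2}\La\eps\le Ca\La^{-2},\qquad|\ell|>k/2.
\end{equation}

We now integrate \eqref{fn} with $n=1$ at the frequency $k-1$, and estimate in $L^2_\zeta(kT/3,2kT/3)$. The initial value is zero, the final value is at most $C\La a$, and $\nu Q_1$ contributes at most $Ca$. A field mode $\ell$ multiplies a profile of frequency $j=k-1-\ell$ evaluated at $\zeta-\ell t$, and $\pa_{v_1}$ has symbol $i(\zeta-\ell t-jt)$.

Let $|\ell|\le k/2$. Then $|j|\ge k/3$, and $|\zeta-\ell t|\ge kT/6$ for $t\le T/3$. Use \eqref{fnb} with $\pa_x^{N-4}Y^4$ for $t\le T/3$ and with $\pa_x^N$ afterwards. The profile has norm at most $C\La a(1+t)^4T^{-4}$. So these modes contribute at most $CkT\La^2\eps aT^{-4}\le Ca$.

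Let $|\ell|>k/2$. The Cauchy-Schwarz inequality gives
\[
\Big\|\int_0^TV(t)G(t,\zeta-\ell t)\,dt\Big\|_{L^2_\zeta}\le C\La^{-3}\sup_t|V|\,\sup_t\|\br\zeta G\|.
\]
By \eqref{fnb} the profiles, weighted by $\br\zeta^2$, have norm at most $C\La\eps\br j^{-3}$. Hence replacing $U$ by $U^0$ costs $C\La a$, by \eqref{vac}. After this replacement, the mode $\ell=-k$ and the terms without the factor $jt$ are $O(a)$. In the one remaining term we use \eqref{prof}, at the cost $C\La a$. What is left is
\[
-\frac{ic_1}2\,a\eps\int_0^Tt\cos(kt)\,e^{-(\zeta-kt)^2/2}\,dt=-ic_2\,a\eps k^{-2}\big(\zeta\cos\zeta+O(1)\big),\qquad c_2>0.
\]
Its norm is at least $ca\eps T(T/k)^{1/2}\ge c\La^2a$. Thus $\La^2\le C\La$, which is false for large $\La$. \qed

\subsection{A chain of echoes between light waves}

For $\nu=0$, the function
\[
F^b=\M\big\{1+2e^{1/2}\eps(\cos v_3-\cos v_2)\cos(x-tv_1)\big\}
\]
solves \eqref{VMB} with zero field. Indeed it is freely transported, and if $M_1(v_1)$ is the standard Gaussian, then
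\[
\iint[1,v_2,v_2^2]F^b\,dv_2dv_3=[1,\ 0,\ 1+2\eps\cos(x-tv_1)]\,M_1.
\]
The linearized system for $W=[G,U]$ consists of
\begin{equation}\label{lb}
\pa_tG+v_1\pa_xG+\Phi\cdot\na_vF^b=H,\qquad\int H\,dv=0,
\end{equation}
and the Maxwell equations with the charge and current of $G$. We always take $G(0)=0$ and $B(0)=0$.

The equation for $\iint G\,dv_2dv_3$ does not contain $\eps$, so $E_1$ obeys the Volterra equation with symbol $D_\parallel$. Write $E_2=-\pa_tA$ and $B=\pa_xA$, with $A$ of zero mean. Then $G_1=\iint v_2G\,dv_2dv_3+AM_1$ satisfies
\begin{gather*}
\pa_tG_1+v_1\pa_xG_1+\pa_xA\,\pa_{v_1}\big[(1+2\eps\cos(x-tv_1))M_1\big]=\iint v_2H\,dv_2dv_3,\\
(\pa_t^2-\pa_x^2+1)A=\int G_1\,dv_1.
\end{gather*}
Eliminating $G_1$, we find for $j\ge1$
\begin{equation}\label{A}
\begin{gathered}
A_j''+(j^2+1)A_j-\CK_{jj}A_j=\eps\CK_{j,j+1}A_{j+1}+\eps\CK_{j,j-1}A_{j-1}+s_j,\\
\CK_{jl}A(t)=\int_0^tjl(t-s)e^{-(jt-ls)^2/2}A(s)\,ds,
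\end{gathered}
\end{equation}
where $\|(s_j(t))\|_{\ell^2}\le C\int_0^t\|\br v^3H\|\,ds$. The left side has Laplace symbol $D_\perp(z,j)$.

\begin{lemma}\label{up}
There is $C_0\ge1$ such that, if $C_0\sqrt\eps\le\sigma\le1$, $T\ge2/\eps$ and $W(0)=0$, then
\[
\|W(t)\|\le T^C\sup_{s\le t}e^{\sigma(t-s)}\|\br v^3H(s)\|,\qquad t\le T.
\]
\end{lemma}

\begin{proof}
Use the norm of $L^2(e^{-2\sigma s}ds)$ on $[0,t]$. By Lemma \ref{disp}, the norm of $[A_j',jA_j]$ is at most $C/\sigma$ times that of the right side of \eqref{A}. Since $\tau e^{-\sigma\tau}\le1/\sigma$, Schur's test bounds $\CK_{jl}A_l$ by $C/\sigma$ times the norm of $lA_l$, for $l=j\pm1$. So the coupling has norm at most $C\eps/\sigma^2$ and is absorbed. Together with $|D_\parallel|\ge c$, this bounds $U$ in $L^2(e^{-2\sigma s}ds;L^2)$. Duhamel's formula in \eqref{lb} then bounds $\|\br v^3G\|$ pointwise in time, and the Maxwell energy identity bounds $\|U\|$. Each of these steps loses at most a power of $T$.
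\end{proof}

\begin{lemma}\label{down}
Given $\lambda>0$, there is $L\ge1$ such that the following holds for small $\eps$. Let $k_0=\lfloor L\eps^{-1/2}\rfloor$ and $T=k_0^5$. The solution with $H=0$ and $E(0)=(0,\sin k_0x,0)$ satisfies
\[
\max_{t\le T}e^{-t/k_0}\|U(t)\|\ge e^{(\lambda+1)k_0}.
\]
\end{lemma}

\begin{proof}
Multiplying by a constant, we take $A_j(0)=0$ and $A_j'(0)=\de_{jk_0}$. Set $k_1=k_0^2$, $n=\lfloor\theta_0k_0\rfloor$ and $k=k_0-n$, where $\theta_0<1/2$ is a small absolute constant. The constants in this proof do not depend on $L$, and $\eps$ is small in terms of $L$.

\emph{Step 1: rough bounds.} The argument of Lemma \ref{up} with $\sigma=1$ and a Neumann series give
\begin{equation}\label{neu}
\|e^{-t}A_j\|_{L^2(0,\infty)}\le C(C\eps)^{|j-k_0|}.
\end{equation}
In $\CK_{jl}$ put $\tau=jt-ls$, so that $j(t-s)=\tau+(l-j)s$. For $l=j-1$ we have $\tau\ge s$, so the kernel has Gaussian decay in $s$. Let $\varrho_j=(2-j/k_1)/k_1$ and $N_j=\|e^{-\varrho_jjt}A_j\|_{L^2}$. Schur's test, Lemma \ref{disp} and \eqref{neu} give $N_{k_1}\le C$ and, for $k\le j<k_1$,
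\[
N_j\le C+C\|(1+s)e^{-\varrho_j(j+1)s}A_{j+1}\|_{L^2}\le C+Ck_1^2N_{j+1}.
\]
Hence
\begin{equation}\label{rough}
\|e^{-2jt/k_1}A_j\|_{L^2}\le e^{k_0^3},\qquad k\le j\le k_1.
\end{equation}

\emph{Step 2: a recursion.} By \eqref{rough}, $a_j(z)=\int_0^\infty e^{-jzt}A_j\,dt$ is analytic in $\re z>2/k_1$. The same transform of $\CK_{jl}A_l$ is
\[
\frac lj\int_0^\infty e^{-lzs}A_l(s)\int_{(j-l)s}^\infty\big(\tau+(l-j)s\big)e^{-\tau^2/2-z\tau}\,d\tau\,ds.
\]
For $|z|\le2$ the inner integral is $O(e^{-s^2/4})$ if $l=j-1$, and it is $\sqrt{2\pi}e^{z^2/2}(s-z)+O(e^{-s^2/4})$ if $l=j+1$. Therefore, for $k\le j<k_1$,
\begin{equation}\label{rec0}
D_\perp(jz,j)\,a_j=\frac{\sqrt{2\pi}\,\eps}j\,e^{z^2/2}\big(-\pa_z-(j+1)z\big)a_{j+1}+\de_{jk_0}+r_j.
\end{equation}
Here $r_j$ is analytic in $|z|<2$. By \eqref{neu}, on any disc $|z-i|\le C/k_1$ it is bounded by $\eps_j:=(C\eps)^{\max(1,|j-k_0|)}$.

We have $D_\perp(jz,j)=j^2(z^2+1)+z\int_0^\infty e^{-\tau^2/2-z\tau}d\tau$. Near $i$ this function has a single zero,
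\[
i-\omega j^{-2}+O(j^{-4}),\qquad\omega=\tfrac12\int_0^\infty e^{-\tau^2/2-i\tau}\,d\tau,\qquad\re\omega>0.
\]
To leading order these zeros lie on one ray from $i$, and we evaluate $a_j$ on the opposite ray. Put $d_0=4/\re\omega$ and $d_*=d_0+5$, and introduce the variable $y$ by
\[
z=i+\omega(d_0-y)/k_1.
\]
The zero is at $y=d_j$, where $d_j=d_0+k_0^2/j^2+O(k_0^2/j^4)$. Now \eqref{rec0} becomes
\begin{equation}\label{rec}
a_j=\kappa_j\,\frac{1+O(1/k_1)}{d_j-y}\big(\pa_y+O(j/k_1)\big)a_{j+1}+\frac{(2i\omega)^{-1}\de_{jk_0}+O(\eps_j)}{d_j-y}.
\end{equation}
The $\kappa_j$ are constants with $|\kappa_j|=c_3\eps k_0^4/j^3$ and $c_3>0$. Each $O(\cdot)$ is an analytic function obeying the indicated bound on $|y|\le2d_*$.

\emph{Step 3: majorants.} For power series in $y$, write $\psi\ll\phi$ if each coefficient of $\psi$ is bounded in modulus by that of $\phi$. Let
\[
\CM_j=(d_j-y)^{-1}\pa_y,\qquad\CM_j^+=(|d_j|-y)^{-1}\pa_y.
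\]
Let $\phi$ be a positive combination of nonempty products of the functions $(|d_j|-y)^{-1}$. Each coefficient of $\phi$ is at most $d_*$ times the next one. Hence $\phi\ll d_*\phi'$, and $b\phi\ll2\sup_{|y|\le2d_*}|b|\,\phi$ for analytic $b$. Consequently, if $\psi\ll\phi$, the operator which follows $\kappa_j$ in \eqref{rec} maps $\psi$ to $\CM_j\psi$ plus an error $\ll C(j/k_1)\CM_j^+\phi$.

For $k\le l\le k_1$ define
\[
\Pi_l=\CM_k^+\cdots\CM_{l-1}^+(|d_l|-y)^{-1}\big|_{y=0},\qquad P_l=|\kappa_k\cdots\kappa_{l-1}|\,\Pi_l.
\]
The number $\Pi_l$ is a nonnegative combination of the coefficients of $(|d_l|-y)^{-1}$ of order at most $l-k$. The number $\Pi_{l+1}$ is the same combination for $(|d_l|-y)^{-1}(|d_{l+1}|-y)^{-2}$. Since $|d_l/d_{l+1}|\le1+C/l$, we get $c\Pi_l\le\Pi_{l+1}\le Cl^2\Pi_l$. Thus
\begin{equation}\label{P}
P_l\le\big(C/(\eps k_0)\big)^{k_0-l}P_{k_0}\quad(l\le k_0),\qquad P_l\le(C\eps k_0^3)^{l-k_0}P_{k_0}\quad(l\ge k_0).
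\end{equation}

Iterate \eqref{rec} from $j=k$ to $j=k_1-1$ and set $y=0$. The expression $\CM_k\cdots\CM_{k_0-1}(d_{k_0}-y)^{-1}$ at $y=0$ is a sum of $(2n-1)!!$ monomials of degree $2n+1$ in the $1/d_j$. Each of them has argument $O(n/k_1)$. So the sum has modulus at least $\Pi_{k_0}/2$, and $\Pi_{k_0}\ge(2n-1)!!\,d_*^{-2n-1}$. The errors in the $n$ operators add at most $((1+C/k_0)^n-1)\Pi_{k_0}$, which is below $\Pi_{k_0}/4$ once $\theta_0$ is fixed small. Hence the source $\de_{jk_0}$ contributes at least $cP_{k_0}$ in modulus.

The source $O(\eps_l)$ contributes at most $C^{1+|l-k_0|}\eps_lP_l$. The same bound, with $l=k_1$, holds for the terminal function $a_{k_1}$. Indeed, by \eqref{neu} it is $O(\eps_{k_1})$ on a disc $|y|\le c$, and only its coefficients of order at most $k_1$ enter. By \eqref{P}, all these terms together are at most $CL^4P_{k_0}/k_0$. Therefore
\[
\big|a_k|_{y=0}\big|\ge cP_{k_0}\ge c(c\eps k_0n)^n\ge c(c\theta_0L^2)^n\ge e^{(\lambda+2)k_0},
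\]
provided $L$ is large in terms of $\lambda$.

At $y=0$ we have $k\re z=4k/k_1\ge2/k_0$. By \eqref{rough}, the times $t\ge T$ contribute at most $1$ to the integral defining $a_k$. So $\max_{t\le T}e^{-t/k_0}|A_k(t)|\ge e^{(\lambda+2)k_0}/(2k_0)$, which proves the lemma.
\end{proof}

\subsection{Failure of Landau damping for analytic data}\ 

\noindent{\bf Proof of Theorem \ref{t4}:}
By Lemma \ref{loc} it suffices to prove a strict inequality for $\nu=0$. Take $L$, $k_0$ and $T$ from Lemma \ref{down}, and put $K=\lceil C_0L\rceil$ and $n=5(2K+1)$. Constants may now depend on $\lambda$. The data are
\[
F_0=F^b(0),\qquad E_0=(0,a\sin k_0x,0),\qquad B_0=0,
\]
with $0\le a\le e^{-(\lambda+1)k_0}$ to be chosen. They satisfy (a). For $W=[G,U]$ let
\[
\|W\|_r=\sum_{i+|\alpha|\le r}\|\br v^i\pa_{x,v}^\alpha G\|+\|U\|_{H^r}.
\]

\emph{Step 1: an approximate solution.} Let $W^1$ be the solution in Lemma \ref{down}. For $2\le j\le K$, let $W^j$ solve the linearized system with zero data and $H=-\sum_{0<i<j}\Phi^i\cdot\na_vG^{j-i}$. Define
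\[
\Theta=\max_{j\le K}\,\max_{t\le T}\,e^{-t/k_0}\|U^j(t)\|^{1/j}\ \ge e^{(\lambda+1)k_0},
\]
and let $t_*$ be a time at which the maximum is attained. We claim that, for each $r$,
\begin{equation}\label{Wj}
\|W^j(t)\|_r\le T^{C_r}(\Theta e^{t/k_0})^j,\qquad j\le K,\quad t\le T.
\end{equation}
Since $F^b$ has only the spatial modes $0,\pm1$, Gronwall's inequality and induction on $j$ give $\|e^{|\pa_x|}W^j\|_r\le\exp(T^{C_r})$. Cutting the spatial frequencies at a power of $T$, we get $\|U^j\|_{H^r}\le T^{C_r}\|U^j\|+1$. This proves \eqref{Wj} for the fields. For $G^j$ it follows by induction from Duhamel's formula for free transport.

Let $b(t)=T^{-M}e^{(t-t_*)/k_0}$, with $M$ large, and let $a_*=b(0)/\Theta$. For $0\le a\le a_*$ and $t\le t_*$ we have $\|a^jW^j\|_r\le T^{C_r}b^j$. Moreover $\|a_*^jU^j(t_*)\|=T^{-Mj}$ for some $j\le K$. The coefficients of a polynomial of degree $K$ are controlled by its supremum on $[0,1]$. Hence there is $a\in[0,a_*]$ such that $W^{\rm app}=\sum_{j\le K}a^jW^j$ satisfies
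\begin{equation}\label{app}
\|U^{\rm app}(t_*)\|\ge cT^{-MK}.
\end{equation}

\emph{Step 2: the exact solution.} Let $W=[F-F^b,U]$. Work on the largest interval $[0,t_1]\subset[0,t_*]$ on which $\|U\|_{H^n}\le T^{-2}$. Put $p=\frac14-\frac t{8T}$, and let $y(t)$ be the Sobolev norm of order $n$ of $e^{p|v|^2}(F-F^b)$, built from the derivatives $\pa_x$ and $T^{-1}\na_v$. In the energy estimate of Lemma \ref{loc}, each commutator is bounded by $C(T^{-1}+T\|U\|_{H^n})\br v\le C\br v/T$. Its growth in $v$ is absorbed by the damping $|v|^2/(8T)$. Hence
\[
y'\le CT^{-1}y+C(1+\eps t)\|U\|_{H^n},\qquad\tfrac d{dt}\|U\|_{H^n}\le Cy.
\]
So the solution exists and is smooth on $[0,t_1]$, with $\|W\|_n\le T^C$. These inequalities also give $\|U(t)\|_{H^n}\le e^{-k_0/2}$ for $t\le\min(t_1,\eps^{-1/3})$.

The remainder $W^{\rm r}=W-W^{\rm app}$ solves the linearized system with zero data and
\[
H=-\sum_{i,j\le K,\ i+j>K}a^{i+j}\Phi^i\cdot\na_vG^j-\Phi^{\rm r}\cdot\na_v(G^{\rm app}+G^{\rm r})-\Phi^{\rm app}\cdot\na_vG^{\rm r}.
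\]
Suppose $\|W^{\rm r}\|\le b^{K+1/2}$ up to some time. Interpolation with $\|W^{\rm r}\|_n\le T^C$ gives $\|W^{\rm r}\|_5\le T^Cb^K$, and so $\|\br v^3H\|\le T^Cb^{K+1}$. Lemma \ref{up} with $\sigma=K/k_0$ yields $\|W^{\rm r}\|\le T^Cb^{K+1}$, where $C$ does not depend on $M$. For large $M$ this improves the assumption. Thus $\|W^{\rm r}\|\le b^{K+1/2}$ on $[0,t_1]$.

If $t_1<t_*$, then $\|U(t_1)\|_{H^n}=T^{-2}$. If $t_1=t_*$, then $\|U(t_1)\|\ge cT^{-MK}$ by \eqref{app}. In both cases $\|U(t_1)\|_{H^n}\ge\eps^C$, which forces $t_1\ge\eps^{-1/3}$. Also $t_1\le T\le\eps^{-3}$. Hence (b) holds with any integer $m>\max(n,3C)$. \qed

\medskip

We close with what is not proved here. Theorem \ref{t3} gives growth of the left side of \eqref{main} by a power of $\min(\eps/\nu,1/\eps)$, but it does not describe the later evolution. In Theorem \ref{t4} the number $\nu_0$ comes from a continuity argument. The echo chain formally needs only a time of order $1/\eps$, so we expect the threshold to be of order $\nu$ for analytic data as well. A proof would require Lemma \ref{down} in the presence of collisions. We also do not treat the whole space, where the weakly damped low frequencies of \cite{Duan} enter.

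\end{document}
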